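\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}

\renewcommand{\O}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\dst}{\delta_{\mathrm{st}}}
\newcommand{\Wp}{W_{\mathrm{pend}}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
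\DeclareMathOperator{\len}{length}

\title[The local Miyaoka--Yau inequality]{The local Miyaoka--Yau inequality for wildly ramified curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local Miyaoka--Yau inequality $c_1^2\le 2c_2$ for all degenerations of curves of genus at least $2$ over discrete valuation rings with perfect residue field, with no hypothesis on ramification. Concretely, if $X/K$ is such a curve, $\dst$ is the normalized number of nodes of its semistable reduction, and $c$ is the base change conductor of its Jacobian, then $4c\le -\Art(X/K)-\dst\le 12c$. The constant $4$ is optimal, even among wildly ramified curves. This extends to positive and mixed characteristic a theorem of Tan, who proved it for complex families after settling a conjecture of Xiao. It follows that semistable reduction never increases the normalized discriminant of a curve, and that relatively minimal isotrivial fibrations satisfy $K^2\le 8\chi$ in every characteristic.
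\end{abstract}

\maketitle

\section{Introduction}

We prove that the Chern numbers of a degenerate fiber in a family of curves satisfy $c_1^2\le 2c_2$ over any discrete valuation ring with perfect residue field. For complex families this is due to Tan (\cite{Tan1}, \cite{Tan2}). The new case is that of wild ramification, in equal or mixed characteristic. To our knowledge, even the inequality $c_2\ge0$ was open in that case.

\subsection{Main theorem}
Let $K$ be a complete discretely valued field with ring of integers $\O_K$ and algebraically closed\footnote{The results apply to any discrete valuation ring with perfect residue field, because minimal regular models, N\'eron models and conductors are compatible with passage to the completed strict Henselization.} residue field $k$. Let $X/K$ be a smooth, projective, geometrically connected curve of genus $g\ge2$, with minimal regular model $\X$. Its \emph{Artin conductor} is
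\[
\Art(X/K)=\chi(X_{\overline K})-\chi(\X_k)-\Sw(X/K).
\]
Here $\chi$ is the $\ell$-adic Euler characteristic and $\Sw(X/K)$ is the Swan conductor of $H^1(X_{\overline K},\mathbb Q_\ell)$. By a theorem of Saito (\cite{Saito}), $-\Art(X/K)$ is the valuation of Deligne's discriminant of $\X$. When $\X$ is semistable, it is the number of nodes of $\X_k$.

Choose a finite Galois extension $L/K$ such that the minimal regular model $\X(L)$ of $X_L$ is semistable (\cite{DM}). The following invariants measure how much is lost in passing from $\X$ to $\X(L)$. None of them depends on $L$.

\begin{defn}\label{Dchern}\hfill
\begin{enumerate}[(i)]
\item The \emph{stable discriminant} $\dst(X)$ is the number of nodes of $\X(L)_k$ divided by $[L:K]$. We set $c_2(X)=-\Art(X/K)-\dst(X)$.
\item Fix a nonzero rational differential on $X$. Pull back the relative canonical divisors that it defines on $\X$ and on $\X(L)$ to a regular model of $X_L$ lying above both, and call the results $A$ and $B$. Then $A-B$ is vertical, and we set $c_1^2(X)=(A+B)\cdot(A-B)/[L:K]$.
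\item Let $\mathcal J$ and $\mathcal J(L)$ be the N\'eron models of the Jacobians of $X$ and $X_L$. The \emph{base change conductor} (\cite{Chai}) is
\[
c(X)=\frac1{[L:K]}\len_{\O_L}\frac{\Lie\mathcal J(L)}{(\Lie\mathcal J)\otimes\O_L}.
\]
\end{enumerate}
\end{defn}

For complex families, $c_1^2(X)$ and $c_2(X)$ are the \emph{Chern numbers of the singular fiber} introduced by Tan (see also \cite{LuTan}). In all characteristics they satisfy a Noether formula, recalled in Proposition~\ref{Pnoether}:
\begin{equation}\label{Enoether}
12\,c(X)=c_1^2(X)+c_2(X).
\end{equation}

Our main result is the following.

\begin{theorem}[Local Miyaoka--Yau inequality]\label{Tmain}
For every $K$ and $X$ as above, $0\le c_1^2(X)\le 2c_2(X)$. Equivalently,
\[
4\,c(X)\ \le\ -\Art(X/K)-\dst(X)\ \le\ 12\,c(X).
\]
If $c_1^2(X)=2c_2(X)$, then $\X_k$ is a multiple of a reduced nodal curve.
\end{theorem}

The inequality $c_1^2\ge0$ is the easy part of the theorem.

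\begin{remark}
The constants $2$ and $4$ cannot be improved over any $K$. Example~\ref{Xoptimal} gives equality for curves that become semistable over a prescribed cyclic extension of prime degree, tame or wild.
\end{remark}

\begin{corollary}\label{Cbasechange}
We have $\dst(X)\le-\Art(X/K)$. Moreover, for every finite separable extension $M/K$,
\[
-\Art(X_M/M)\le -3\,[M:K]\Art(X/K).
\]
\end{corollary}

The first assertion is the higher genus analog of the inequality $-v(j)\le v(\Delta_{\min})$ for elliptic curves. Xiao conjectured that the basic invariants of a complex fibration, suitably normalized, cannot increase under base change, and Tan proved this in \cite{Tan1}. Theorem~\ref{Tmain} establishes the same statement in every characteristic for base changes that achieve semistable reduction. For other base changes we obtain it only with the factor $3$ above, and we do not know whether that factor is needed.

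When $L/K$ can be taken tame, the invariants of Definition~\ref{Dchern} are determined by the combinatorics of a normal crossings model, and this is what underlies the complex proofs. It is no longer true when $L/K$ is wild. Formulas relating $c(X)$ to Artin conductors and to the singularities of $\X(L)/\Gal(L/K)$ appear in work of Halle and Nicaise (\cite{HN}) and of Eriksson, Halle and Nicaise (\cite{EHN2}), but those singularities have been resolved explicitly only in special cases. One also cannot appeal to the global Miyaoka--Yau inequality, which is false in characteristic $p$ (\cite{Szpiro}).

Summing Theorem~\ref{Tmain} over the fibers of a surface gives the next corollary. Over $\mathbb C$ it is due to Serrano (\cite{Serrano}) and Tan (\cite{Tan2}).

\begin{corollary}\label{Cisotrivial}
Let $S\to B$ be a relatively minimal fibration of a smooth projective surface over an algebraically closed field of any characteristic. Suppose that the generic fiber is smooth of genus at least $2$ and that the smooth fibers are all isomorphic. Then $K_S^2\le 8\chi(\O_S)$.
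\end{corollary}

\subsection{Method of proof}
By \eqref{Enoether}, the goal is to show that $c_1^2\le 8c$. As the ground field grows from $K$ to $L$, the self-intersection $\kappa$ of the canonical divisor drops by $c_1^2$, and the degree $\lambda$ of the determinant of cohomology drops by $c$. We want to compare the two drops one cyclic extension of prime degree at a time. The obstacle is that the minimal regular models over the intermediate fields are hard to control.

We therefore replace $\kappa$ and $\lambda$ by logarithmic versions $\kappa^{\log}$ and $\lambda^{\log}$, which can be computed on any normal crossings model and agree with $\kappa$ and $\lambda$ over $L$. The first is the self-intersection of the nef part of the log canonical divisor. The second is an average over the divisors $\fl{uF}$, where $F$ is the special fiber and $0\le u\le1$. Replacing $(\kappa,\lambda)$ by $(\kappa^{\log},\lambda^{\log})$ over $K$ is a combinatorial step, which we handle by counting the blowups that resolve $\X_k$.

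For a cyclic extension of prime degree, we encode the ramification in a vertical divisor $\Theta$ on a normal crossings model over the smaller field. Filtering the structure sheaf of the cover gives a lower bound for the drop in $\lambda^{\log}$. An extremal property of the nef part gives an upper bound for the drop in $\kappa^{\log}$. Each bound is a sum of one term linear in $\Theta$ and one term for each node of the special fiber. The linear terms are in the ratio $8$, and at each node the ratio is at most $6$. No explicit resolution of a wild singularity is needed.

Several ingredients come from earlier work. The divisors $\fl{uF}$ are those used in \cite{EHN1} to compute Edixhoven's jumps. Up to normalization, $\Theta$ is the different function of Cohen, Temkin and Trushin (\cite{CTT}), which Waeterschoot applied to base change of arithmetic surfaces in \cite{Wae}. Our description of the nef part is the peeling of Fujita (\cite{Fujita}), expressed through slopes as in \cite{BN}. The combinatorial step is essentially Tan's inequality. We prove what we need of each of these.

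\subsection{Other results}
The proof also gives two statements that may be useful elsewhere.
\begin{itemize}
\item The wild part of Theorem~\ref{Tmain} holds separately (Theorem~\ref{Twild}). In particular,
\[
\dst(X)\le\beta(X)+\Sw(X/K),
\]
where $\beta(X)$ is the value that the stable discriminant would have in the tame case, computed from the multiplicities of a normal crossings model. Thus the Swan conductor bounds the total thickness of the nodes that the reduction type does not predict.
\item Proposition~\ref{Paverage} is an exact Riemann--Roch formula for the average of the rounded-down translates of any real vertical divisor. No Dedekind sums appear in it.
\end{itemize}

\subsection{Outline of paper}
In \S\ref{Snoether} we define $\kappa$ and $\lambda$ and rephrase the theorem in terms of them. The invariants $\kappa^{\log}$ and $\lambda^{\log}$ are constructed in \S\ref{Snef} and \S\ref{Saverage}, and are compared with $\kappa$ and $\lambda$ in \S\ref{Sfiber}. In \S\ref{Slocal} we study a cyclic extension of prime degree along one component of the special fiber, and in \S\ref{Sstep} we bound its total contribution. The main theorem and its corollaries are deduced in \S\ref{Sproof}.

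\section*{Notation and conventions}
All extensions $M/K$ are finite and separable, hence totally ramified. We write $\pi_M$ for a uniformizer of $M$, and $v$ for the valuation with $v(\pi_K)=1$. A \emph{model} of $X_M$ is a proper flat $\O_M$-scheme with generic fiber $X_M$, and $\X(M)$ is the minimal regular one. An \emph{snc model} is a regular model whose reduced special fiber has smooth components that meet transversely, at most two at any point. Two components may meet more than once.

We use the following facts from \cite[Chapters 8 and 9]{Liu}. Any finite set of models is dominated by an snc model. Morphisms of regular models of $X_M$ are compositions of blowups at closed points. Every divisorial valuation of the function field that extends $v$ corresponds to a component of some snc model. Finally, a vertical divisor $V$ on a regular model satisfies $V^2\le0$, with equality only for multiples of the special fiber.

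Divisors have real coefficients, and $\fl{\,\cdot\,}$ is applied to each coefficient. A \emph{component} always means a component of the special fiber. A divisor is \emph{nef} if it has non-negative degree on every component. We fix a nonzero rational differential $\eta$ on $X$, and write $K_\Y$ for its divisor as a section of $\omega_{\Y/\O_M}$. On an snc model $\Y$ we put
\[
F=\operatorname{div}(\pi_M)=\sum m_EE,\qquad \Delta=\sum E,\qquad K_\Y^{\log}=K_\Y+\Delta-F.
\]

\section{Rephrasing the inequality via the Noether formula}\label{Snoether}

In this section, we express $c(X)$ and $c_1^2(X)$ as the variations of two functions of the ground field.

Let $C$ be a bounded complex of finitely generated $\O_M$-modules, with an identification of $C\otimes M$ with $R\Gamma(X_M,\omega^{i})$ for some $i\ge0$. Define $\deg C\in\mathbb Z$ by the equality of lattices
\[
\det C=\pi_M^{-\deg C}\cdot\bigl(\det R\Gamma(\X,\omega_{\X/\O_K}^{i})\otimes\O_M\bigr).
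\]
This integer is an alternating sum of lengths of torsion modules and of indices of lattices. These may be computed over $\O_M$ or over $\O_K$, since the two rings have the same residue field. For a line bundle $\mathcal L$ on a model of $X_M$ that extends $\omega^i$, we abbreviate $\deg R\Gamma(\mathcal L)$ to $\deg\mathcal L$. If the model $\Y$ is regular and $D$ is an integral vertical divisor, Riemann--Roch gives
\begin{equation}\label{ERR}
\deg\mathcal L(D)=\deg\mathcal L+\mathcal L\cdot D+\tfrac12D\cdot(D-K_\Y).
\end{equation}
We write $h_\Y(D)=\deg\O_\Y(D)$. In particular, $h_\Y(D+F)=h_\Y(D)+1-g$. The number $h_\Y(0)$ is unchanged by blowing up a closed point, so it is the same for all regular models of $X_M$.

Call a divisor $A$ on a regular model $\Y$ of $X_M$ \emph{admissible} if $A-K_\Y$ is vertical. After blowing up we may assume that $\Y$ maps to $\X$. Let $A_0$ be the pullback of $K_\X$, and set
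\[
\langle A\rangle=\frac{(A+A_0)\cdot(A-A_0)}{[M:K]}.
\]
By the projection formula, $\langle A\rangle$ is invariant under pullback to regular models over $M$ or over extensions of $M$. For vertical $V$ we have
\begin{equation}\label{Esquare}
\langle A+V\rangle=\langle A\rangle+\frac{2A\cdot V+V^2}{[M:K]}.
\end{equation}

\begin{lemma}\label{Lcompare}
Let $A$ and $B$ be admissible divisors on the same regular model, with $A$ nef. Suppose that for each component $E$ with $A\cdot E>0$, the coefficient of $E$ in $B$ is at most its coefficient in $A$. Then $\langle B\rangle\le\langle A\rangle$.
\end{lemma}
\begin{proof}
The vertical divisor $V=B-A$ satisfies $A\cdot V\le0$ and $V^2\le0$. Apply \eqref{Esquare}.
\end{proof}

\begin{defn}
For an extension $M/K$, let $\lambda(M)=h_{\X(M)}(0)/[M:K]$ and $\kappa(M)=\langle K_{\X(M)}\rangle$.
\end{defn}

Thus $\lambda(K)=\kappa(K)=0$.

\begin{prop}\label{Pnoether}
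If $\X(L)$ is semistable, then
\[
c_1^2(X)=-\kappa(L),\qquad c(X)=-\lambda(L),\qquad c_2(X)=\kappa(L)-12\lambda(L).
\]
\end{prop}
\begin{proof}
The first equality is the definition. By \cite[Theorem 3.1]{LLR}, the kernel and cokernel of the canonical map $H^1(\X,\O_\X)\to\Lie\mathcal J$ have the same length. Hence $\det R\Gamma(\X,\O_\X)=(\det\Lie\mathcal J)^{-1}$. The same holds over $L$, and the second equality follows.

There is a canonical isomorphism $\det R\Gamma(X,\omega^2)\to\det R\Gamma(X,\omega)^{\otimes13}$, compatible with field extension. By \cite[Theorem 1]{Saito}, its order with respect to the lattices given by a regular model is the negative of the Artin conductor of that model. Write $\omega=\omega_{\X(L)/\O_L}$. Comparing $\X(L)$ with $\X$, and using $\deg\omega=\deg\O$ (duality), we get
\[
-[L:K]\,c_2(X)=13\deg\omega-\deg\omega^2=12\deg\O-Q(\omega),
\]
where $Q(\mathcal L)=\deg\mathcal L^2-2\deg\mathcal L+\deg\O$. It remains to check that $Q(\omega)=[L:K]\kappa(L)$.

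The quantity $Q(\mathcal L)$ is invariant under pullback by a morphism $r$ of models of $X_L$. Indeed, the cone of $\O\to Rr_*\O$ is supported on the special fiber, and $\chi(\mathcal G\otimes\mathcal L^i)$ is an affine function of $i$ for any coherent sheaf $\mathcal G$ supported there. Since $Q$ vanishes on the dualizing sheaf of $\X\otimes\O_L$, we have $Q(\O(A_0))=0$ on any regular model dominating $\X\otimes\O_L$ and $\X(L)$. On such a model, \eqref{ERR} gives $Q(\O(A_0+V))=2A_0\cdot V+V^2$ for vertical $V$, as required.
\end{proof}

This proves \eqref{Enoether}. The inequalities of Theorem~\ref{Tmain} now read $0\le-\kappa(L)\le-8\lambda(L)$.

\section{The nef part of the log canonical divisor}\label{Snef}

In this section, we define $\kappa^{\log}$. Let $\Y$ be an snc model of $X_M$. Its dual graph has a vertex for each component and an edge for each node.

\begin{notation}\label{Nslope}
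Let $e$ be an edge from $E$ to $E'$. Write $m,m'$ for the multiplicities of $E,E'$ in $F$, and $d,d'$ for their coefficients in a vertical divisor $D$. We put
\[
\gamma_e=\gcd(m,m'),\qquad w_e=\frac{\gamma_e^2}{mm'},\qquad s_e(D)=\frac{mm'}{\gamma_e}\left(\frac{d'}{m'}-\frac dm\right),
\]
and call $w_e$ the \emph{weight} of $e$ and $s_e(D)$ the \emph{slope} of $D$ along $e$. The slope changes sign when $e$ is reversed.
\end{notation}

From $E\cdot F=0$ we get $E^2=-\sum_{e\text{ from }E}m'/m$. Therefore, for vertical $D$ and $D'$,
\begin{equation}\label{Eenergy}
D\cdot E=\frac1{m_E}\sum_{e\text{ from }E}\gamma_es_e(D),\qquad D\cdot D'=-\sum_ew_e\,s_e(D)\,s_e(D').
\end{equation}
By adjunction, $K_\Y^{\log}\cdot E=2g_E-2+\val(E)$, where $g_E$ is the genus of $E$ and $\val(E)$ is its valence.

\begin{defn}\label{Dpeel}
A \emph{peeling} of $\Y$ is a decomposition $K_\Y^{\log}=P+N$ with $N$ vertical, together with an orientation of some of the edges. The oriented edges and their heads are called \emph{pendant}. We require the following.
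\begin{enumerate}[(i)]
\item There is no oriented cycle. At a pendant vertex all edges are pendant, and exactly one points inward.
\item $N$ has coefficient $0$ at each non-pendant vertex and slope $1$ along each pendant edge.
\item $P$ is nef, and $P\cdot E=0$ for each pendant vertex $E$.
\end{enumerate}
\end{defn}

By (i), each pendant vertex is reached from a non-pendant vertex by a unique oriented path, and both ends of a non-pendant edge are non-pendant. Hence $N\ge0$, $P\cdot N=0$, and $N^2=-\Wp$, where $\Wp$ is the total weight of the pendant edges.

A \emph{twig} is a maximal chain $E_1,\dots,E_r$ of rational components in which $E_r$ has valence $1$ and the others have valence $2$.

\begin{lemma}\label{Lpeel}\hfill
\begin{enumerate}[\upshape(i)]
\item If $\phi\colon\Y'\to\Y$ is a morphism of snc models of $X_M$, every peeling of $\Y$ induces a peeling of $\Y'$ with nef part $\phi^*P$.
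\item Every snc model has a peeling.
\item The number $\langle P\rangle$ depends only on $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), we may assume that $\phi$ blows up one point, with exceptional curve $E'$. If the point is a node, then $K_{\Y'}^{\log}=\phi^*K_\Y^{\log}$. Its edge is subdivided, and the slope of $\phi^*N$ along each new edge equals the old slope of $N$. Take $N'=\phi^*N$, and give both new edges the orientation of the old one, if it had one. If the point lies on a single component, then $K_{\Y'}^{\log}=\phi^*K_\Y^{\log}+E'$. Take $N'=\phi^*N+E'$ and orient the new edge toward $E'$. The slope along it is $1$.

For (ii), note that $\sum m_E(2g_E-2+\val(E))=2g-2>0$, so the graph is not a chain of rational curves. Each twig is therefore attached to a vertex $E_0$ that lies in no twig. Contracting a $(-1)$-curve in a twig gives another snc model. By (i) we may thus assume that all curves in twigs have self-intersection at most $-2$.

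Orient each twig away from $E_0$, and define $N$ by Definition~\ref{Dpeel}(ii). The multiplicities along a twig satisfy $m_{i-1}+m_{i+1}=-E_i^2\,m_i$, with $m_{r+1}=0$. Hence $\gamma_e=m_r$ on each of its edges, and $m_0\ge2m_r$. By \eqref{Eenergy}, $N\cdot E_i=0$ for $1\le i<r$ and $N\cdot E_r=-1$, so $P$ has degree $0$ on the twig. If $E$ is a non-pendant vertex with $a$ non-pendant edges, then
\[
P\cdot E=2g_E-2+a+\sum_{\text{twigs at }E}\left(1-\frac{m_r}{m_E}\right),
\]
and each term of the sum is at least $1/2$. This is non-negative if $g_E>0$ or $a\ge2$. If $g_E=0$ and $a=1$, then $E$ carries at least two twigs, since otherwise it would lie in one, so again $P\cdot E\ge0$. If $a=0$, then $E$ is the only non-pendant vertex and $m_E\,P\cdot E=2g-2>0$.

For (iii), by (i) it suffices to compare the nef parts $P$ and $P'$ of two peelings of one model. Where $P\cdot E>0$, the coefficient of $P$ is that of $K_\Y^{\log}$, which is at least that of $P'$. Lemma~\ref{Lcompare} gives $\langle P'\rangle\le\langle P\rangle$, and we conclude by symmetry.
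\end{proof}

\begin{defn}
We set $\kappa^{\log}(M)=\langle P\rangle$, for any peeling of any snc model of $X_M$.
\end{defn}

\section{An averaged Riemann--Roch formula}\label{Saverage}

In this section, we define $\lambda^{\log}$. Let $\Y$ be an snc model of $X_M$, and put
\[
S=-\sum_EE^2,\qquad W=\sum_ew_e,\qquad q(s)=s^2+\{s\}(1-\{s\}).
\]
Here $\{s\}$ is the fractional part. The even function $q$ agrees with $s^2$ at the integers and is linear between them.

\begin{prop}\label{Paverage}
For a vertical divisor $D$, let $I(D)=\int_0^1h_\Y(\fl{uF+D})\,du$. Then
\begin{align}
I(0)&=h_\Y(0)-\tfrac14(F-\Delta)\cdot K_\Y+\tfrac18\Delta^2-\tfrac1{24}S+\tfrac1{12}W,\label{EI0}\\
I(D)&=I(0)-\tfrac12D\cdot K_\Y^{\log}-\tfrac12\sum_ew_e\,q(s_e(D)).\label{EID}
\end{align}
\end{prop}
\begin{proof}
Let $B_1(x)=\{x\}-\frac12$ and $B_2(x)=\frac16-\{x\}(1-\{x\})$. Writing $D=\sum d_EE$, we have
\[
\fl{uF+D}=uF+D-\tfrac12\Delta-\epsilon_u,\qquad \epsilon_u=\sum_EB_1(um_E+d_E)E.
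\]
Each coefficient of $\epsilon_u$ has mean $0$ and mean square $1/12$ on $[0,1]$. The Fourier series of $B_1$ and $B_2$ are $-\sum_{l\ne0}e^{2\pi ilx}/(2\pi il)$ and $\sum_{l\ne0}e^{2\pi ilx}/(2\pi^2l^2)$. For an edge as in Notation~\ref{Nslope}, only the pairs of frequencies $(-lm'/\gamma_e,\,lm/\gamma_e)$ contribute to the next integral, so
\[
\int_0^1B_1(um+d)B_1(um'+d')\,du=\frac{\gamma_e^2}{mm'}\sum_{l\ne0}\frac{e^{2\pi ils_e(D)}}{4\pi^2l^2}=\frac{w_e}2B_2(s_e(D)).
\]
Hence $\int_0^1\epsilon_u^2\,du=-S/12+\sum_ew_eB_2(s_e(D))$. Now \eqref{ERR} gives
\[
2I(D)-2h_\Y(0)=\left(D-\tfrac12\Delta\right)^2-\left(D+\tfrac12F-\tfrac12\Delta\right)\cdot K_\Y-\tfrac1{12}S+\sum_ew_eB_2(s_e(D)).
\]
Setting $D=0$ gives \eqref{EI0}. Subtracting that case, and substituting $D^2=-\sum_ew_es_e(D)^2$ and $D\cdot(K_\Y+\Delta)=D\cdot K_\Y^{\log}$, gives \eqref{EID}.
\end{proof}

Let $\phi\colon\Y'\to\Y$ be the blowup of a closed point, with exceptional curve $E'$ and special fiber $F'$. Then $\fl{uF'}-\phi^*\fl{uF}$ is $0$ or $E'$. In either case \eqref{ERR} gives $h_{\Y'}(\fl{uF'})=h_\Y(\fl{uF})$. So the following definition does not depend on $\Y$.

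\begin{defn}
We set $\lambda^{\log}(M)=I(0)/[M:K]$.
\end{defn}

\begin{remark}\label{Rtop}
Suppose that $\X(L)$ is both semistable and snc. Then $F=\Delta$, so $\fl{uF}=0$ for $0\le u<1$. Also $K_{\X(L)}^{\log}=K_{\X(L)}$ is nef, so there is a peeling with $N=0$. Hence $\lambda^{\log}(L)=\lambda(L)$ and $\kappa^{\log}(L)=\kappa(L)$.
\end{remark}

\section{The contribution of the special fiber}\label{Sfiber}

In this section, we compare the two pairs of invariants over $K$. Put
\[
\lambda_0=\lambda(K)-\lambda^{\log}(K),\qquad \kappa_0=\kappa(K)-\kappa^{\log}(K).
\]
Let $\Y\to\X$ be any snc model of $X$, obtained by $\rho$ blowups and having $\nu$ nodes, and fix a peeling. We have $\langle K_\Y\rangle=-\rho$ and $\langle P\rangle=\langle K_\Y^{\log}\rangle+\Wp$. Thus \eqref{EI0} and \eqref{Esquare} give
\begin{equation}\label{Ezero}
\begin{aligned}
\lambda_0&=\tfrac14(F-\Delta)\cdot K_\Y-\tfrac18\Delta^2+\tfrac1{24}S-\tfrac1{12}W,\\
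\kappa_0&=2(F-\Delta)\cdot K_\Y-\Delta^2+\rho-\Wp.
\end{aligned}
\end{equation}

\begin{lemma}\label{Lbeta}
Let $\beta(X)=W-\Wp$ be the total weight of the non-pendant edges. Then
\[
12\lambda_0-\kappa_0=\chi(\X_k)-\chi(X_{\overline K})-\beta(X).
\]
In particular, $\beta(X)$ does not depend on $\Y$ or on the peeling.
\end{lemma}
\begin{proof}
Since $S=2\nu-\Delta^2$, the left side equals $(F-\Delta)\cdot K_\Y-\Delta^2+\nu-\rho-\beta(X)$. By adjunction, $\chi(\Y_k)=-\Delta\cdot K_\Y-\Delta^2+\nu$ and $\chi(X_{\overline K})=-F\cdot K_\Y$. Finally, $\chi(\X_k)=\chi(\Y_k)-\rho$.
\end{proof}

On a model with no $(-1)$-curve in a twig, $\beta(X)$ is the sum of $\gcd(m,m')^2/(mm')$ over the nodes that do not lie on a twig.

\begin{prop}\label{Pfiber}
We have $0\le\kappa_0\le8\lambda_0$. If $\kappa_0=8\lambda_0$, then $\X_k$ is a multiple of a reduced nodal curve.
\end{prop}
\begin{proof}
The pullback of $K_\X$ to $\Y$ is nef, and has positive degree only on strict transforms of components of $\X$. Along these it agrees with $K_\Y$, and $K_\Y\ge K_\Y^{\log}\ge P$. So $\kappa_0\ge0$ by Lemma~\ref{Lcompare}.

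By \eqref{Ezero},
\[
8\lambda_0-\kappa_0=\tfrac13(S-3\rho-2W)+\Wp,
\]
so it suffices to show that $S-3\rho\ge2W$ for one choice of $\Y$. We construct $\Y$ from $\X$ by repeatedly blowing up a point at which the snc condition fails. Let $C$ be the reduced special fiber of $\X$. For each center $y$, let $\mu_y\ge1$ be the multiplicity at $y$ of the strict transform of $C$, and let $\varepsilon_y\in\{0,1,2\}$ be the number of exceptional curves through $y$.

Let $\nu_0$ be the number of nodes of $\Y_k$ that lie on no exceptional curve, and let $\nu_1=\nu-\nu_0$. The strict transform of $C$ on $\Y$ has self-intersection $C^2-\sum\mu_y^2$ and has $\nu_0$ nodes. The self-intersections of the exceptional curves add up to $-\rho-\sum\varepsilon_y$. Therefore
\[
S-3\rho=-C^2+2\nu_0+\sum_y(\mu_y^2+\varepsilon_y-2).
\]
Every center is a singular point of the reduced special fiber. So the multiplicity of its exceptional curve is strictly greater than that of each component through it. It follows that the $\nu_1$ nodes on exceptional curves join components of different multiplicities, and so have weight at most $1/2$. Thus $2W\le2\nu_0+\nu_1$.

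Let $x\in\X$ be a center at which $C$ has $r$ branches. If there are $\rho_x$ centers over $x$, including $x$ itself, then there are $\rho_x-1+r$ nodes over $x$. As $C^2\le0$, it is enough to prove that
\begin{equation}\label{Elocalcount}
\sum_{y\text{ over }x}(\mu_y^2+\varepsilon_y-3)\ge r-1.
\end{equation}
A center $y\ne x$ has $\varepsilon_y\ge1$. Its term is non-negative unless $\mu_y=\varepsilon_y=1$, in which case it is $-1$. Let $b$ be the number of centers of this last kind. At such a center a single smooth branch is tangent to the most recent exceptional curve, so this branch was singular at the preceding center. This happens at most once on each branch, and only on branches that are singular at $x$. Hence $\mu_x\ge r+b$. Since $\mu_x\ge2$, the left side of \eqref{Elocalcount} is at least
\[
\mu_x^2-3-b\ \ge\ \mu_x-1-b\ \ge\ r-1.
\]

Suppose that $\kappa_0=8\lambda_0$, so that all these inequalities are equalities. Then $C^2=0$, so $\X_k$ is a multiple of $C$. Each center $x\in\X$ has $\mu_x=2$, and all later centers have $\mu_y=1$, so $x$ is a node or an ordinary cusp of $C$. A cusp would produce a node of weight $1/6<1/2$, so it cannot occur.
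\end{proof}

\section{Local analysis of a cyclic extension of prime degree}\label{Slocal}

In this section and the next, $M/K$ is a cyclic extension of prime degree $n$, which may equal the characteristic of $k$. Let $z=\pi_M$, so that $\O_M=\O_K[z]$. The number $d=v(z-\sigma z)$ is the same for all $\sigma\ne1$ in $\Gal(M/K)$, because each such $\sigma$ is a power of every other.

\begin{notation}\label{Ntheta}
Let $\Y$ be an snc model of $X$, and let $E$ be a component of multiplicity $m$. Let $v_E=\ord_E/m$, a valuation of $K(X)$ extending $v$. For $f\in M(X)$, let $\bar v_E(f)$ be the minimum of the values of $f$ under the extensions of $v_E$ to $M(X)$. Put
\[
t_E=\max_{a\in K(X)}\bar v_E(z-a),\qquad \Theta=\sum_E\left(t_E-\frac1n\right)m_EE.
\]
\end{notation}

The function $\bar v_E$ is Galois invariant, so $\bar v_E(z-a)\le d$. Its values are discrete, so the maximum exists. Taking $a=0$ shows that $\Theta\ge0$. If $M/K$ is tame, then $d=1/n$ and $\Theta=0$.

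\begin{lemma}\label{Lorth}
Choose $y=z-a$ with $\bar v_E(y)=t_E$. Then for all $b_0,\dots,b_{n-1}\in K(X)$,
\[
\bar v_E\Bigl(\sum_jb_jy^j\Bigr)=\min_j\bigl(v_E(b_j)+jt_E\bigr).
\]
\end{lemma}
\begin{proof}
Since the extension is Galois of prime degree, there are three cases.

Suppose that $v_E$ has one extension, with ramification index $n$. The residue fields agree, so the maximality of $t_E$ forces $t_E$ to lie outside the value group of $v_E$. The nonzero terms $b_jy^j$ then have distinct valuations.

Suppose that $v_E$ has one extension, with residue degree $n$ (possibly inseparable). Write $y=by_0$ with $b\in K(X)$ and $y_0$ a unit. By maximality, the residue of $y_0$ does not lie in the residue field of $v_E$. It therefore has degree $n$ over that field, and the formula follows.

Suppose that $v_E$ has $n$ extensions, and let $v'$ be one of them. Then $K(X)$ is dense in $M(X)$ for $v'$, and approximating $z$ shows that $t_E=d$. Write $y=by_0$ with $b\in K(X)$ and $v_E(b)=d$. The $n$ conjugates of $y_0$ are integral for $v'$ and have distinct residues. A nonzero polynomial of degree less than $n$ cannot vanish at all of these residues, and the formula again follows.
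\end{proof}

\begin{lemma}\label{Ldifferent}
Let $\Y'$ be an snc model of $X_M$ with a morphism $r\colon\Y'\to\Y$, and let $E'$ be a component that dominates a component $E$ of $\Y$. Then $E'$ has the same coefficient in $K_{\Y'}^{\log}$ and in $r^*\bigl(K_\Y^{\log}-(n-1)\Theta\bigr)$.
\end{lemma}
\begin{proof}
Write $t=t_E$ and $m=m_E$. Let $R$ be the local ring of $\Y$ at the generic point of $E$, and let $R'=\{\bar v_E\ge0\}$ be its integral closure in $M(X)$. Let $\eta_0$ generate $\omega_{\Y/\O_K}$ over $R$. It also generates the dualizing sheaf of $R[z]=R\otimes\O_M$ over $\O_M$. By duality for the normalization, $\omega_{\Y'/\O_M}$ equals $\mathfrak c\,\eta_0$ at the generic point of $E'$, where $\mathfrak c$ is the conductor of $R[z]\subseteq R'$.

Let $\tau\colon M(X)\to K(X)$ be the coefficient of $z^{n-1}$, which is also the coefficient of $y^{n-1}$. The pairing $\tau(ff')$ is perfect on $R[z]$, so $\mathfrak c=\{f:\tau(fR')\subseteq R\}$. Lemma~\ref{Lorth} gives
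\begin{equation}\label{Etau}
v_E(\tau(ff'))\ge\bar v_E(f)+\bar v_E(f')-(n-1)t.
\end{equation}
Given $f=\sum b_iy^i\ne0$, let $j$ be the largest index with $v_E(b_j)+jt=\bar v_E(f)$. Then
\[
\tau(fy^{n-1-j})=b_j+\sum_{i>j}b_i\,\tau(y^{n-1+i-j}).
\]
The $i$th term of the sum has valuation at least $v_E(b_i)+(i-j)t>v_E(b_j)$. So \eqref{Etau} is an equality for $f'=by^{n-1-j}$, for any $b\in K(X)^\times$. We can choose $b$ with $0\le\bar v_E(f')<1/m$. Since $v_E$ takes values in $\frac1m\mathbb Z$, it follows that
\[
\mathfrak c=\{f:\bar v_E(f)>(n-1)t-1/m\}.
\]

Let $m^*=\ord_{E'}(\pi_K)=nm_{E'}$. Both $t$ and $1/m$ lie in $\frac1{m^*}\mathbb Z$, so a generator of $\mathfrak c$ at $E'$ has valuation $(n-1)t-1/m+1/m^*$. If $o$ is the order of $\eta_0$ along $E'$ as a section of $\omega_{\Y'/\O_M}$, then $o/m^*$ is the negative of this number. Therefore
\[
\frac{o+1-m_{E'}}{m^*}=\frac1m-(n-1)t-\frac1n=\frac{1-m}m-(n-1)\left(t-\frac1n\right).
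\]
This is the assertion, divided by $m^*$, with $\eta_0$ in place of $\eta$. Changing the differential changes both sides equally.
\end{proof}

\section{The contribution of a cyclic extension of prime degree}\label{Sstep}

The goal of this section is the following proposition.

\begin{prop}\label{Pstep}
If $M/K$ is cyclic of prime degree $n$, then
\[
0\ \le\ \kappa^{\log}(K)-\kappa^{\log}(M)\ \le\ 8\bigl(\lambda^{\log}(K)-\lambda^{\log}(M)\bigr).
\]
\end{prop}

We first choose models. Start with an snc model $\Y_0'$ of $X_M$ and a peeling of it. Its components define finitely many divisorial valuations of $M(X)$. Choose an snc model $\Y$ of $X$ on which their restrictions to $K(X)$ all correspond to components, and a peeling $K_\Y^{\log}=P+N$. Finally, let $\Y'$ be an snc model of $X_M$ that dominates $\Y_0'$ and admits a morphism $r\colon\Y'\to\Y$. Let $P'$ be the nef part of the induced peeling of $\Y'$. Since $P'$ is pulled back from $\Y_0'$,
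\begin{equation}\label{Edominate}
\text{every component $E'$ of $\Y'$ with $P'\cdot E'>0$ dominates a component of $\Y$.}
\end{equation}
Let $\Theta$ be as in Notation~\ref{Ntheta}. Write $s_e=s_e(\Theta)$, with pendant edges given their orientation. Put $x_+=\max(x,0)$ and $\varphi(x)=\frac12(q(x)-x)$.

\begin{lemma}\label{Llambda}
The difference $\lambda^{\log}(K)-\lambda^{\log}(M)$ is at least
\[
\frac{n-1}4\,P\cdot\Theta+\sum_{e\text{ \rm non-pendant}}\frac{w_e}{2n}\sum_{j=0}^{n-1}q(js_e)+\sum_{e\text{ \rm pendant}}\frac{w_e}n\sum_{j=0}^{n-1}\varphi(js_e).
\]
\end{lemma}
\begin{proof}
Let $F'$ be the special fiber of $\Y'$, so that $r^*F=nF'$. Fix $u\in[0,1]$ and let $\mathcal A=r_*\O_{\Y'}(\fl{nuF'})$. This is a coherent subsheaf of the constant sheaf $M(X)$ on $\Y$. Its stalk at the generic point of a component $E$ is $\{\bar v_E\ge-u\}$.

Filter $\mathcal A$ by the degree in $z$. Taking the coefficient of $z^j$ identifies the $j$th graded piece with a coherent subsheaf of $K(X)$, equal to $\O_X$ on the generic fiber. For elements of degree at most $j$, the coefficients of $z^j$ and of $y^j$ agree. So by Lemma~\ref{Lorth}, the stalk of this piece at the generic point of $E$ is $\{b:v_E(b)\ge-u-jt_E\}$. The piece is therefore a subsheaf of finite colength of
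\[
\O_\Y\bigl(\fl{uF+\tfrac jnF+j\Theta}\bigr).
\]
The sheaf $R^1r_*\O_{\Y'}(\fl{nuF'})$ has finite length, because $r$ is finite away from finitely many closed points. Both this length and the colengths lower the degree of the cohomology. Since $1,z,\dots,z^{n-1}$ is a basis of $\O_M$ over $\O_K$, we obtain
\[
h_{\Y'}(\fl{nuF'})\le\sum_{j=0}^{n-1}h_\Y\bigl(\fl{uF+\tfrac jnF+j\Theta}\bigr).
\]

Now integrate over $u\in[0,1]$. Adding $F'$ to a divisor changes $h_{\Y'}$ by $1-g$, so the left side gives $n\lambda^{\log}(M)+(1-g)(n-1)/2$. By \eqref{EID} and $F\cdot K_\Y^{\log}=2g-2$, the right side gives
\[
n\lambda^{\log}(K)+(1-g)\frac{n-1}2-\frac{n(n-1)}4\,\Theta\cdot K_\Y^{\log}-\frac12\sum_ew_e\sum_{j=0}^{n-1}q(js_e).
\]
Finally, \eqref{Eenergy} gives $\Theta\cdot K_\Y^{\log}=P\cdot\Theta-\sum_{e\text{ pendant}}w_es_e$, and $\frac{n-1}4s_e=\frac1{2n}\sum_jjs_e$. The lemma follows.
\end{proof}

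\begin{lemma}\label{Lkappa}
The difference $\kappa^{\log}(K)-\kappa^{\log}(M)$ is non-negative, and is at most
\[
2(n-1)\,P\cdot\Theta+\sum_{e\text{ \rm non-pendant}}w_e\,(n-1)^2s_e^2+\sum_{e\text{ \rm pendant}}w_e\bigl((n-1)s_e-1\bigr)_+^2.
\]
\end{lemma}
\begin{proof}
The divisor $r^*P$ is nef, and has positive degree only on components $E'$ that dominate a non-pendant component of $\Y$. Along such an $E'$ it agrees with $r^*K_\Y^{\log}$, whose coefficient is at least that of $K_{\Y'}^{\log}$ by Lemma~\ref{Ldifferent}. As $K_{\Y'}^{\log}\ge P'$, Lemma~\ref{Lcompare} gives $\langle P'\rangle\le\langle P\rangle$. This is the non-negativity.

For the upper bound, let $\Psi$ be the vertical divisor on $\Y$ that agrees with $(n-1)\Theta$ at the non-pendant vertices and has slope $((n-1)s_e-1)_+$ along each pendant edge $e$. It exists and is unique by Definition~\ref{Dpeel}(i). The divisor $\Psi+N-(n-1)\Theta$ vanishes at the non-pendant vertices and has non-negative slope along the pendant edges, so it is effective. In other words,
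\[
P-\Psi\le K_\Y^{\log}-(n-1)\Theta.
\]
Let $E'$ be a component with $P'\cdot E'>0$. It is non-pendant, so $P'$ and $K_{\Y'}^{\log}$ agree along $E'$. By \eqref{Edominate} and Lemma~\ref{Ldifferent}, the coefficient of $E'$ in $r^*(P-\Psi)$ is at most its coefficient in $P'$. Lemma~\ref{Lcompare} now gives
\[
\kappa^{\log}(M)\ge\langle P-\Psi\rangle=\kappa^{\log}(K)-2P\cdot\Psi+\Psi^2.
\]
Since $P$ has degree $0$ on pendant vertices, $P\cdot\Psi=(n-1)P\cdot\Theta$. Evaluating $\Psi^2$ by \eqref{Eenergy} completes the proof.
\end{proof}

\begin{lemma}\label{Ledge}
For every integer $n\ge2$ and every real number $s$,
\[
(n-1)^2s^2\le6\cdot\frac1{2n}\sum_{j=0}^{n-1}q(js),\qquad
\bigl((n-1)s-1\bigr)_+^2\le6\cdot\frac1n\sum_{j=0}^{n-1}\varphi(js).
\]
\end{lemma}
\begin{proof}
Since $q(x)\ge x^2$, the right side of the first inequality is at least $\frac12(n-1)(2n-1)s^2$, which suffices.

The function $\varphi$ agrees with $x(x-1)/2$ at the integers and is linear between them. So it is convex, non-negative, and at least $x(x-1)/2$. We may therefore assume that $x=(n-1)s>1$. Put $\Sigma=\sum_j\varphi(js)$. Convexity gives $\Sigma/n\le\frac12(\varphi(0)+\varphi(x))$, and the trapezoidal rule gives
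\[
\frac1x\int_0^x\varphi\ \le\ \frac1{n-1}\left(\Sigma-\frac{\varphi(0)+\varphi(x)}2\right)\ \le\ \frac\Sigma n.
\]
On the other hand,
\[
\frac1x\int_0^x\varphi\ \ge\ \frac1x\int_1^x\frac{\xi(\xi-1)}2\,d\xi=\frac{(x-1)^2(2x+1)}{12x}\ \ge\ \frac{(x-1)^2}6.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pstep}]
Compare the bounds of Lemmas~\ref{Llambda} and \ref{Lkappa} term by term. The first term in Lemma~\ref{Lkappa} is exactly $8$ times the first term in Lemma~\ref{Llambda}. The edge terms in Lemma~\ref{Llambda} are non-negative, and by Lemma~\ref{Ledge} each edge term in Lemma~\ref{Lkappa} is at most $6$ times the corresponding one.
\end{proof}

\section{Proof of the local Miyaoka--Yau inequality}\label{Sproof}

In this section, we combine Propositions~\ref{Pfiber} and \ref{Pstep}, and then derive the corollaries.

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Choose a Galois extension $L/K$ such that $\X(L)$ is semistable. After enlarging $L$, we may assume that $\X(L)$ is also snc. The group $\Gal(L/K)$ is an inertia group, hence solvable. So there is a tower $K=K_0\subset K_1\subset\dots\subset K_a=L$ of cyclic extensions of prime degree.

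Taking $K_i$ as the ground field multiplies the differences $\kappa^{\log}(K_i)-\kappa^{\log}(K_{i+1})$ and $\lambda^{\log}(K_i)-\lambda^{\log}(K_{i+1})$ by $[K_i:K]$. So Proposition~\ref{Pstep} applies to every step of the tower. Put
\[
\kappa_1=\kappa^{\log}(K)-\kappa^{\log}(L),\qquad\lambda_1=\lambda^{\log}(K)-\lambda^{\log}(L).
\]
Summing over the steps, we obtain
\begin{equation}\label{Ewild}
0\le\kappa_1\le8\lambda_1.
\end{equation}
By Remark~\ref{Rtop} and Proposition~\ref{Pnoether}, $c_1^2(X)=\kappa_0+\kappa_1$ and $c(X)=\lambda_0+\lambda_1$. Proposition~\ref{Pfiber} and \eqref{Ewild} now give $0\le c_1^2(X)\le8c(X)$. By \eqref{Enoether}, this is equivalent to each of the two stated chains of inequalities. If $c_1^2(X)=2c_2(X)$, then $\kappa_0=8\lambda_0$, and the last assertion follows from Proposition~\ref{Pfiber}.
\end{proof}

The numbers $\lambda_0$ and $\beta(X)$ depend only on the combinatorics of an snc model of $X$, by \eqref{Ezero} and Lemma~\ref{Lbeta}. Removing them isolates the wild part of the theorem.

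\begin{theorem}\label{Twild}
We have
\[
0\ \le\ 4\bigl(c(X)-\lambda_0\bigr)\ \le\ \Sw(X/K)+\beta(X)-\dst(X)\ \le\ 12\bigl(c(X)-\lambda_0\bigr).
\]
\end{theorem}
\begin{proof}
We have $c(X)-\lambda_0=\lambda_1$ and $c_2(X)=(12\lambda_0-\kappa_0)+(12\lambda_1-\kappa_1)$. By Lemma~\ref{Lbeta} and the definition of $c_2(X)$, the middle expression equals $12\lambda_1-\kappa_1$. Apply \eqref{Ewild}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cbasechange}]
The first assertion says that $c_2(X)\ge0$. For the second, $\dst(X_M)=[M:K]\dst(X)$, and the N\'eron mapping property gives $c(X_M)\le[M:K]c(X)$. Applying Theorem~\ref{Tmain} to $X_M$ and then to $X$, we find
\[
\frac{-\Art(X_M/M)}{[M:K]}\le\dst(X)+12c(X)\le\dst(X)+3c_2(X)\le-3\Art(X/K).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cisotrivial}]
Let $f\colon S\to B$ be the fibration, and let $b$ be the genus of $B$. Then
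\[
K_{S/B}^2=K_S^2-8(g-1)(b-1),\qquad \deg\det Rf_*\O_S=\chi(\O_S)-(g-1)(b-1).
\]
Curves of genus at least $2$ have finite unramified isomorphism schemes. Hence there is a Galois cover $B'\to B$ over which the minimal regular model of the generic fiber is a product. For the product, both relative invariants vanish. Let $X_x$ be the generic fiber of $f$ over the completion of the function field of $B$ at a closed point $x$. Comparing the two models place by place, and using Proposition~\ref{Pnoether}, we get
\[
K_{S/B}^2=\sum_xc_1^2(X_x),\qquad\deg\det Rf_*\O_S=\sum_xc(X_x).
\]
Therefore $K_S^2-8\chi(\O_S)=\sum_x\bigl(c_1^2(X_x)-8c(X_x)\bigr)\le0$.
\end{proof}

\begin{example}\label{Xoptimal}
Let $L/K$ be any cyclic extension of prime degree $n$, with group $G$, and let $\mathfrak d$ be the exponent of its different. Let $\mathcal C\to\mathcal C_0$ be an \'etale $G$-cover of smooth proper $\O_K$-curves with geometrically connected fibers of genus at least $2$. Such a cover exists whenever $\mathcal C_0$ has ordinary reduction. Let $g$ be the genus of $\mathcal C$.

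The diagonal action of $G$ on $\mathcal C\otimes\O_L$ is free. The quotient $\X$ is therefore regular, with special fiber $n\,(\mathcal C_0)_k$, and it is the minimal regular model of its generic fiber $X$. Since $\mathcal C\otimes\O_L\to\X$ is \'etale, the pullback of $K_\X$ exceeds the canonical divisor of $\mathcal C\otimes\O_L$ over $\O_L$ by $\mathfrak d$ times the special fiber. Hence $c_1^2(X)=4(g-1)\mathfrak d/n$.

By the Lefschetz formula, $H^1(X_{\overline K},\mathbb Q_\ell)$ is the sum of two trivial representations of $G$ and $(2g-2)/n$ copies of the regular representation. The latter has Swan conductor $\mathfrak d-n+1$. As $\dst(X)=0$, we get
\[
c_2(X)=(2g-2)\left(1-\frac1n\right)+\frac{2g-2}n(\mathfrak d-n+1)=\frac{2(g-1)\mathfrak d}n.
\]
Thus $c_1^2(X)=2c_2(X)>0$, whether $L/K$ is tame or wild.
\end{example}

\end{document}
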